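# Asymptotically linear iterated function systems with infinite memory: exact tails for ARCH(∞) processes and directed polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given i.i.d. random functions $\Psi_v:[0,\infty)\to[0,\infty)$ that are asymptotically linear at infinity, we consider the recursion $X_v=\Psi_v(\sum_g a_gX_{v-g})$. The index runs through $\mathbb Z$ or through a space-time lattice, and the sum may involve the whole past. Under stability, moment and nonlattice assumptions we show that an unbounded stationary solution satisfies $\mathbb P[X_v>t]\sim Ct^{-\kappa}$ with $0<C<\infty$. This extends the Kesten–Goldie theorem to recursions without a finite-dimensional Markov representation. It gives the exact tails of ARCH(∞) and FIGARCH processes, and of the limiting partition function of directed polymers on $\mathbb Z^d$ in the entire weak disorder phase. The proof replaces Markov renewal theory by a boundary Harnack principle for the linearized system.

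## 1 Introduction

Let $\mathbb V=\mathbb Z\times\mathbb Z^d$ with $d\ge0$. The first coordinate of a site is its *time*, and the sites with a given time form a *layer*. Attach to the sites i.i.d. copies $\Psi_v$ of a random function $\Psi:[0,\infty)\to[0,\infty)$ such that

$$\sup_{x\ge0}|\Psi(x)-Ax|\le B \tag{1}$$

for some random variables $A,B\ge0$. Given numbers $a_g\ge0$ which vanish unless $g\in\mathbb V$ has time at least 1, consider the recursion

$$X_v=\Psi_v(Y_v),\qquad Y_v=\sum_g a_gX_{v-g}. \tag{2}$$

If $d=0$ and only $a_1$ is nonzero, this is an asymptotically linear iterated function system (ALIFS) in the sense of Alsmeyer, Brofferio and Buraczewski [1]. Our aim is to find the tail of a stationary solution for general kernels $(a_g)$. The following models have the form (2).

- (i) *ARCH(∞) and FIGARCH processes* [2, 19]: $d=0$ and $\Psi(x)=Z^2(\beta+x)$.
- (ii) *Lindley recursions with memory*: $d=0$ and $\Psi(x)=(Ax+B')^+$.
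- (iii) *Spatial populations with immigration*: $\Psi(x)=Ax+B$, with a dispersal kernel $(a_g)$.
- (iv) *Directed polymers*: $\Psi(x)=Ax$, with the kernel of simple random walk.

The classical theory starts with Kesten [16], who treated affine recursions on $\mathbb R^m$, and with Goldie's implicit renewal theory [10]. It has been extended to asymptotically linear maps [1, 18], to general invertible matrices [12] and to triangular ones [6], and it covers GARCH models of finite order [3]. The main tool is renewal theory for a random walk modulated by the direction of a finite-dimensional vector. On trees, independence of the subtrees again leads to a one-dimensional renewal equation [11, 17].

Neither reduction is available for (2). The direction now ranges over an infinite-dimensional simplex, and the terms of $Y_v$ are dependent even in their extremes. For ARCH(∞), conditions for stationarity and for finite moments are known [7, 8, 9], but we know of no tail asymptotics beyond the finite-order case. For polymers, the closest result known to us is due to Junk and Lacoin [15], who determined the tail up to multiplicative constants.

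Our approach has three steps. We first show that the linearized system is unlikely to grow unless a fixed fraction of its mass sits at one site. We then steer all such localized states to a common one. Together, these facts show that tail functionals at two different heights are asymptotically proportional, uniformly in the ratio of the heights. This uniformity forces an exact power law.

Several ingredients have earlier sources. The comparison with a linear system follows [1]. Restarting at a heavy site, comparing with a point mass by convexity, and the link between growth and localization come from the work of Junk and Lacoin [14, 15]. We also use the good-$\lambda$ method [4], Kesten's idea of inserting words with a dominant eigenvector [16], and the oscillation argument known from boundary Harnack principles [13].

## 2 Basic assumptions and main results

Throughout, the triples $(\Psi_v,A_v,B_v)$ are i.i.d. and satisfy (1). The kernel is not identically zero, and only finitely many $a_g$ in each layer are positive. A *stationary solution* is a random field $X$ with translation-invariant law which satisfies (2) and has the following property: for each $n$, the triples at times $\ge n$ are independent of the $X_v$ at times $<n$.

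Give a path $u_0,\dots,u_k$ the weight $\prod_{i<k}A_{u_i}a_{u_i-u_{i+1}}$. Let $W_v$ be the total weight of the paths from $0$ to $v$, so that $W_0=1$. Put

$$M=\sup_vW_v,\qquad \kappa=\sup\{r>0:\mathbb EM^r<\infty\}.$$

For a one-step recursion, $M$ is the supremum of a multiplicative random walk and $\kappa$ is the Kesten exponent. We distinguish two cases.

**Case 1 (subcritical case).** There is $s\in(0,1]$ with $\sum_v\mathbb EW_v^s<\infty$, and $X$ is any stationary solution with $\mathbb EX_0^s<\infty$. The first condition holds if $\mathbb EA^s\sum_ga_g^s<1$. Without loss of generality $B\ge1$.

**Case 2 (conservative case).** Here $\Psi(x)=Ax$ and $\mathbb EA\sum_ga_g=1$, and we put $B=0$ and $s=1$. The total weight of the paths from $v$, stopped on first reaching a time $\le-n$, is a martingale in $n$ with mean one. We let $X_v$ be its limit and assume $\mathbb EX_0=1$ (*weak disorder*).

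Our moment assumption is

$$\mathbb EA^p+\mathbb EB^p<\infty\quad\text{for some }p>\kappa,\text{ with }p>2\text{ in Case 2}. \tag{3}$$

In particular $\kappa<\infty$. Any one of the following will serve as the nonlattice condition.

- **(N1)** For each $\eta>0$, $\mathbb P[t<A<(1+\eta)t]>0$ for all sufficiently large $t$.
- **(N2)** $d=0$, $\gcd\{j:a_j>0\}=1$, and $\sum_ja_jx^j$ is not a rational function.
- **(N3)** Case 2 holds, $a_{(1,e)}=1/(2d)$ for the $2d$ unit vectors $e$, and $a_g=0$ otherwise.

Note that (N1) puts no restriction on the kernel, while (N2) and (N3) require neither a density nor unboundedness of $A$.

**Theorem 2.1.** *In Case 1 or Case 2, assume (3) and one of (N1)–(N3). If $X_0$ has unbounded support, then*

$$\lim_{t\to\infty}t^\kappa\,\mathbb P[X_0>t]=C\in(0,\infty).$$

*The same holds, with other constants, for $Y_0$. Under (N1) or (N2) it also holds for every nontrivial finite sum $\sum_vy(v)X_v$ with nonnegative coefficients. The support is unbounded whenever $\Psi(x)\ge Ax$ and $\mathbb P[X_0>0]>0$, in particular in Case 2.*

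Thus the exponent depends only on the kernel and the law of $A$. The proof does not give a closed formula for $C$, and it does not cover coefficients of both signs.

### 2.1 Examples

**ARCH(∞).** Let $R_n=\sigma_nZ_n$ and $\sigma_n^2=\beta+\sum_{j\ge1}a_jR_{n-j}^2$, where $\beta>0$ and the $Z_n$ are i.i.d. Suppose that

$$\mathbb E|Z|^{2s}\sum_ja_j^s<1\quad\text{for some }s\in(0,1].$$

This is the existence condition of [7], and for $s=1$ it is the usual finite-variance condition [8]. We consider the causal stationary solution.

**Theorem 2.2.** *Suppose that $Z$ is Gaussian or Student. Alternatively, suppose that $Z$ has all moments, $\mathbb P[Z^2\sum_ja_j>1]>0$ and (N2) holds. Then*

$$\mathbb P[|R_0|>t]\sim Ct^{-2\kappa}\quad\text{and}\quad\mathbb P[\sigma_0>t]\sim C't^{-2\kappa}$$

*with $C,C'\in(0,\infty)$. If $\mathbb EZ^2\sum_ja_j=1$, as for FIGARCH, then $\kappa=1$.*

**Directed polymers.** Let $(\omega_{n,x})$ be i.i.d. and nonconstant, with $\Lambda(\beta)=\log\mathbb Ee^{\beta\omega}<\infty$ for all $\beta$. For simple random walk $S$ on $\mathbb Z^d$, the normalized partition function is

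$$\mathcal Z_n=E^S\exp\Big(\sum_{k=1}^n\beta\,\omega_{k,S_k}-n\Lambda(\beta)\Big).$$

Let $\mathcal Z_\infty$ be its limit and $p^*=\sup\{r:\sup_n\mathbb E\mathcal Z_n^r<\infty\}$.

**Theorem 2.3.** *For every $\beta>0$ with $\mathbb P[\mathcal Z_\infty>0]>0$,*

$$\lim_{t\to\infty}t^{p^*}\,\mathbb P[\mathcal Z_\infty>t]\in(0,\infty).$$

In [15] it is shown that $t^{p^*}\mathbb P[\mathcal Z_\infty>t]$ stays between two positive constants. Theorem 2.3 shows that it converges. In contrast with the tree, where a nonlattice assumption is required [17], this is true even for Bernoulli environments.

### 2.2 Structure of the paper

Section 3 introduces the linearized system and a convex tail functional. Section 4 proves the localization estimate, and Section 5 shows how to steer localized states. Theorem 2.1 is proved in Section 6, and the examples are revisited in Section 7.

## 3 Prerequisites

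Put $q=p/s>1$. The letters $c,C$ denote positive constants that may change from line to line.

### 3.1 The associated linear system

For an array $y=(y(v))_{v\in\mathbb V}$ and $x>0$, write

$$|y|=\sum_v|y(v)|^s,\qquad |y|_\infty=\sup_v|y(v)|^s,\qquad x\cdot y=x^{1/s}y .$$

Both $|\cdot|$ and $|\cdot|_\infty$ satisfy the triangle inequality, and $|x\cdot y|=x|y|$. We call $|y|$ the *mass* of $y$. For $y\ge0$ put

$$\xi(y)=\Big(\sum_vy(v)X_v\Big)^s .$$

With $\mathbf a_v(w)=a_{v-w}$ we have $\xi(\delta_0)=X_0^s$ and $\xi(\mathbf a_0)=Y_0^s$. Also $|\mathbf a_0|<\infty$. In Case 1 this follows from $W_{-g}\ge A_0a_g$.

A *state* is a nonnegative array of finite mass whose support is bounded above in time and finite in each layer. Given a state $y$, list the sites that can be reached from its support as $v_1,v_2,\dots$, by decreasing time and lexicographically within each layer. The *exploration* of $y$ is defined by $y_0=y$ and

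$$y_n=y_{n-1}+y_{n-1}(v_n)\,\big(A_{v_n}\mathbf a_{v_n}-\delta_{v_n}\big).$$

So step $n$ *treats* the site $v_n$: it replaces $X_{v_n}$ by its linear approximation $A_{v_n}Y_{v_n}$. Put

$$w_n=y_{n-1}(v_n)^s,\qquad D_n=\sum_{k\le n}w_kB_{v_k}^s,\qquad N_n=|y_n|+D_n,\qquad N^*(y)=\sup_nN_n .$$

Let $\mathscr F_n$ be generated by the triples at $v_1,\dots,v_n$. We use two facts about a stopping time $\tau$ without further comment. Given $\mathscr F_\tau$, the continuation is the exploration of $y_\tau$, up to idle steps. Moreover, the $X_v$ at untreated sites are independent of $\mathscr F_\tau$.

For $y=\delta_0$ we have $y_n(v)\le W_v$, with equality just before $v$ is treated. Hence $\sup_n|y_n|_\infty=M^s$ in this case.

**Lemma 3.1.** *We have $\mu:=\mathbb EN^*(\delta_0)<\infty$. For every state $y$, almost surely,*

$$N^*(y)\le\sum_vy(v)^sN^*(\delta_v),\qquad |\xi(y)-\xi(y_n)|\le D_n,\qquad \xi(y)\le N^*(y).$$

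*Proof.* The exploration is linear in $y$ and $t\mapsto t^s$ is subadditive. This gives the first inequality. The second follows from subadditivity and $|X_v-A_vY_v|\le B_v$.

In Case 1, $N^*(\delta_0)\le\sum_vW_v^sB_v^s$. This sum is integrable because $W_v$ and $B_v$ are independent. Further, $|y_n|\le\sum_{k>n}w_k$, so that $\mathbb E\xi(y_n)\le\mathbb E|y_n|\,\mathbb EX_0^s\to0$. Hence $\xi(y)\le\lim D_n\le N^*(y)$.

In Case 2, the martingales defining the $X_v$ are uniformly integrable. By linearity, $|y_n|=\mathbb E[\xi(y)\mid\mathscr F_n]\to\xi(y)$. This proves the third inequality and shows that $X$ solves (2).

It remains to bound $\mu$ in Case 2, for which we argue as in [14]. Choose $K$ with $\mathbb E(X_0\wedge K)\ge3/4$. For $y\ne0$, the variable $|y|^{-1}\sum_vy(v)(X_v\wedge K)$ lies in $[0,K]$ and has mean at least $3/4$. Therefore $\mathbb P[\xi(y)>|y|/2]\ge1/(4K)$. Stopping the exploration of $\delta_0$ when its mass exceeds $t$ gives

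$$\mathbb P[N^*(\delta_0)>t]\le4K\,\mathbb P[X_0>t/2].$$

Integration over $t$ completes the proof. ∎

**Lemma 3.2.** *If $X_0$ has unbounded support, then for every $r>1$,*

$$\liminf_{t\to\infty}\frac{\mathbb P[X_0^s>rt]}{\mathbb P[X_0^s>t]}\ge\mathbb P[M^s>r]. \tag{4}$$

*The support is unbounded if $\Psi(x)\ge Ax$ and $\mathbb P[X_0>0]>0$.*

*Proof.* Explore $\delta_0$ until the first time $\tau$ with $|y_\tau|_\infty>r$. Then $\{\tau<\infty\}=\{M^s>r\}$. If $v$ is a site of maximal weight at time $\tau$, then

$$X_0^s\ge|y_\tau|_\infty X_v^s-D_\tau .$$

So the ratio in (4) is at least $\mathbb P[\tau<\infty,\ (|y_\tau|_\infty-r)t\ge D_\tau]$, which tends to $\mathbb P[\tau<\infty]$.

If $\Psi(x)\ge Ax$, the term $D_\tau$ can be dropped. Then $\mathbb P[X_0^s>rt]\ge\mathbb P[M^s>r]\,\mathbb P[X_0^s>t]$ for all $t>0$. Since $\kappa<\infty$, the variable $M$ is unbounded, and hence so is $X_0$. ∎

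### 3.2 A convex tail functional

From now on, $X_0$ has unbounded support. With $f(u)=(u-1)^+$, define

$$F(y)=\mathbb Ef(\xi(y)),\qquad G(x)=\mathbb Ef(xX_0^s)=x\int_{1/x}^\infty\mathbb P[X_0^s>t]\,dt .$$

The functional $F$ is translation invariant. Monotonicity and Jensen's inequality, applied to $\xi(y)\le\sum_vy(v)^sX_v^s$, give

$$G(|y|_\infty)\le F(y)\le G(|y|). \tag{5}$$

Fix $q'\in(\kappa/s,q)$. By the definition of $\kappa$, there is $r>1$ with $\mathbb P[M^s>r]>r^{-q'}$. Iterating (4), we get $\mathbb P[X_0^s>\lambda t]\ge c\lambda^{-q'}\mathbb P[X_0^s>t]$ for all $\lambda\ge1$ and $t>0$. Consequently

$$G(\lambda x)\le C\lambda^{q'}G(x)\quad(\lambda\ge1,\ x>0),\qquad G(x)\ge cx^{q'}\quad(0<x\le1). \tag{6}$$

We also need an elementary inequality. If $u,u'\ge0$, $|u-u'|\le\zeta$ and $0<\theta\le1/2$, then

$$|f(u)-f(u')|\le\theta f(2u)+\theta f(\zeta/\theta). \tag{7}$$

To see this, put $u_0=u\wedge u'$ and apply convexity to $u_0+\zeta=(1-2\theta)u_0+\theta(2u_0)+\theta(\zeta/\theta)$.

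## 4 Localization

A state whose mass is spread over many sites obeys a law of large numbers.

**Lemma 4.1.** *For each $\eta>0$ there is $\varepsilon>0$ such that $\mathbb P[N^*(y)>2\mu]\le\eta$ whenever $|y|\le1$ and $|y|_\infty\le\varepsilon$.*

*Proof.* The variables $T_v=N^*(\delta_v)$ are the translates of one integrable function of the i.i.d. triples. Choose a bounded function $T_0'$ of finitely many triples with $\mathbb ET_0'\le\mu$ and $\mathbb E|T_0-T_0'|\le\eta\mu/4$. Let $T_v'$ be its translates. By Markov's inequality,

$$\mathbb P\Big[\sum_vy(v)^s|T_v-T_v'|>\mu/2\Big]\le\eta/2 .$$

The sum $\sum_vy(v)^sT_v'$ has mean at most $\mu$. Its variance is at most $C\sum_vy(v)^{2s}\le C\varepsilon$, because the $T'_v$ are finitely dependent. Chebyshev's inequality and Lemma 3.1 give the claim. ∎

Call an array $y\ne0$ *$\varepsilon$-localized* if $|y|_\infty\ge\varepsilon|y|$. For $L\ge2$, define

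$$\sigma_L=\inf\{n:\ y_n\text{ is }\varepsilon\text{-localized and }|y_n|\ge L|y|\},\qquad U_L=\sup_{n\le\sigma_L}N_n .$$

Up to time $\sigma_L$, the mass has a moment of order $q$, although $N^*(\delta_0)$ does not.

**Proposition 4.2.** *For all sufficiently small $\varepsilon>0$, all $L\ge2$ and all states $y\neq0$,*

$$\mathbb EU_L^q\le C\,(L/\varepsilon)^q\,|y|^q .$$

*Proof.* By scaling we may assume $|y|=1$. Let $\rho=\sigma_L\wedge m$ and $U=\max_{n\le\rho}N_n$. We prove a bound that does not depend on $m$.

With $\Xi_n=A_{v_n}^s|\mathbf a_0|+B_{v_n}^s$ we have $N_n-N_{n-1}\le w_n\Xi_n$. By (3), $\mathbb E\Xi_1^q<\infty$, so that $\mathbb EU^q<\infty$. Put $J=\max_{n\le\rho}w_n\Xi_n$. The definition of $\sigma_L$ gives

$$|y_n|_\infty\le L\vee\varepsilon|y_n|\qquad(n<\sigma_L). \tag{8}$$

Let $K=4\mu+2$ and $\eta=K^{-q}/2$, and take $\varepsilon$ so small that Lemma 4.1 applies. For $t\ge L/\varepsilon$, let $\tau$ be the first time with $N_\tau>t$. On the event $\{U>Kt,\ J\le t\}$ we have $N_\tau\le2t$ and $\tau<\rho$, hence $|y_\tau|_\infty\le2\varepsilon t$ by (8). On this event we also have $N^*(y_\tau)>4\mu t$. Lemma 4.1, applied to $(2t)^{-1}\cdot y_\tau$, shows that

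$$\mathbb P[U>Kt]\le\mathbb P[J>t]+\eta\,\mathbb P[U>t].$$

Integrating against $qt^{q-1}dt$ and absorbing the last term gives

$$\mathbb EU^q\le2K^q\big((L/\varepsilon)^q+\mathbb EJ^q\big). \tag{9}$$

Since $\Xi_n$ is independent of $\mathscr F_{n-1}$, we have $\mathbb EJ^q\le C\,\mathbb E\sum_{n\le\rho}w_n^q$. By (8), $w_n\le L+\varepsilon U$ for $n\le\rho$.

In Case 1, $\sum_{n\le\rho}w_n\le D_\rho\le U$ because $B\ge1$.

In Case 2, $A$ is not constant, since otherwise $M\le1$. So $\sum_{n\le\rho}w_n^2$ is a fixed positive multiple of the predictable quadratic variation of the stopped martingale $|y_n|$. As $q>2$, Burkholder's inequality [4] gives $\|(\sum_{n\le\rho}w_n^2)^{1/2}\|_q\le C\|U\|_q$.

With $j=1$ in Case 1 and $j=2$ in Case 2, Hölder's inequality now yields

$$\mathbb EJ^q\le C\,\big(L+\varepsilon\|U\|_q\big)^{q-j}\,\|U\|_q^{\,j},$$

where $C$ does not depend on $\varepsilon$, $L$ or $m$. If $\|U\|_q\ge L/\varepsilon$, the right side is at most $C(2\varepsilon)^{q-j}\mathbb EU^q$. For small $\varepsilon$ this can be absorbed into the left side of (9). Let $m\to\infty$ to finish. ∎

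## 5 Transfer operators

Under (N1) or (N2), let $\mathcal Y$ be the set of all states. Under (N3), let $\mathcal Y$ consist of the states that are carried by two consecutive layers and by sites whose coordinate sums all have the same parity. In every case $\mathcal Y$ contains $\delta_0$ and $\mathbf a_0$, and it is preserved by translations, scaling and exploration.

The nonlattice conditions enter only through the next result.

**Proposition 5.1.** *There is an array $z\ge0$ with $0<|z|<\infty$ and the following property. For all $\varepsilon,\theta\in(0,1)$ and $K\ge1$ there are $R,c>0$ such that, for each $y\in\mathcal Y$ with $|y|\le K$ and $|y|_\infty\ge\varepsilon$,*

$$\mathbb P\big[\,|y_n-z'|\le\theta|z'|\text{ for some }n\text{ and some translate }z'\text{ of }R\cdot z\,\big]\ge c .$$

*Proof.* Let $v$ be a site with $y(v)^s\ge\varepsilon$. Its weight can only grow until it is treated. By Lemma 3.1, the mass stays below $2\mu K$ until then with probability at least $1/2$. After enlarging $K$, we may therefore assume that $v$ is the first site to be treated.

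*Condition (N1).* Take $z=\mathbf a_0$ and $\eta>0$ with $\eta^s\le\theta/2$. Choose $r$ so large that $K\le\theta r^s|z|/2$ and that $\mathbb P[t<A<(1+\eta)t]>0$ for all $t\ge rK^{-1/s}$. This probability is lower semicontinuous in $t$, so it is bounded below on $[rK^{-1/s},r\varepsilon^{-1/s}]$.

Hence $r<y(v)A_v<(1+\eta)r$ with a probability bounded below. On this event,

$$|y_1-r\mathbf a_v|\le K+\eta^sr^s|z|\le\theta\,|r\mathbf a_v| .$$

So $R=r^s$ works.

*Conditions (N2) and (N3).* The support of $A$ contains points $t^-$ and $t^+$ with

$$t^-\sum_ga_g<1<t^+\sum_ga_g .$$

Indeed, without such a $t^+$ the sum $\sum_vy_n(v)$ never increases, so $M\le1$. Without such a $t^-$ we would have $\sum_vW_v=\infty$ in Case 1, and a constant $A$ in Case 2.

*Step 1: a dominant eigenvector.* We construct a positive linear operator $Q$ that describes the exploration for a periodic choice of weights from $\{t^-,t^+\}$. It will satisfy, uniformly for $|y|\le1$,

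$$\big|\rho^{-n}Q^ny-\ell(y)z\big|\to0, \tag{10}$$

where $\rho>1$ and $\ell$ is a positive linear functional, bounded on $\{|y|\le1\}$. We also show that the numbers

$$u_k=\rho^{-k}(Q^k\delta_0)(0)$$

converge to $u=\ell(\delta_0)z(0)\in(0,1)$ and are not eventually constant.

Under (N2), index the sites by their distance $j\ge0$ back from $v$. Treating the first site with weight $t^+$ and shifting the indices gives

$$(Qy)(j)=y(j+1)+t^+y(0)a_{j+1}.$$

Choose $\rho>1$ such that $b_j=t^+a_j\rho^{-j}$ is a probability distribution. Then $(u_k)$ is its renewal sequence, and $u_k\to u=1/\sum_jjb_j\in(0,1)$ by the discrete renewal theorem. The function $\sum_ku_kx^k=1/(1-\sum_jb_jx^j)$ is not rational, so $(u_k)$ is not eventually constant. Moreover,

$$(Q^ny)(0)=\sum_{j\le n}\rho^{n-j}u_{n-j}\,y(j),\qquad (Q^ny)(j)=y(n+j)+t^+\sum_{i=1}^n(Q^{n-i}y)(0)\,a_{i+j}.$$

Dominated convergence gives (10), with $\ell(y)=\sum_j\rho^{-j}y(j)$ and $z(j)=ut^+\sum_{i\ge1}\rho^{-i}a_{i+j}$.

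Under (N3), first treat the rest of the layer of $v$. With a probability bounded below, $A_v\ge1$ and the mass stays bounded. We then have a state on a single layer with an entry of at least $\varepsilon/(2d)$. Place this entry at the origin, so that the state lives on the even sublattice of $\mathbb Z^d$.

Let $P$ be the transition operator of simple random walk. Let $T$ be multiplication by $t^+$ on a large cube centered at the origin and by $t^-$ outside it. Put $Q=(PT)^2$, acting on $\ell^1$ of the even sublattice. This is a finite-rank perturbation of $(t^-P)^2$, whose norm is less than 1. The principal eigenvalue of $P$ on the cube tends to 1 as the cube grows, so the spectral radius $\rho$ of $Q$ exceeds 1 for a large cube.

If $t^->0$, then $Q$ is positive, quasi-compact, irreducible and aperiodic. If $t^-=0$, its powers are determined by a primitive matrix on the even sites of the cube. In both situations the Perron–Frobenius theorem gives (10), with $z$ and $\ell$ strictly positive on those sites. In particular $0<u<1$.

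Finally, $u_k=\rho^{-k}\langle\delta_0,S^{2k}\delta_0\rangle$ for the self-adjoint operator $S=T^{1/2}PT^{1/2}$. If $(u_k)$ were eventually constant, the spectral theorem would give $S^4\delta_0=\rho S^2\delta_0$. This is impossible, because only the left side charges sites at distance 4.

*Step 2: adjusting the amplitude.* By (10) we have $Qz=\rho z$, $\ell Q=\rho\ell$ and $\ell(z)=1$. Changing the weight at the origin from $t^+$ to $t^-$ replaces $Q$ by $Q'=Q(I+hE)$. Here $E$ is the projection onto the coordinate $0$, and $h=t^-/t^+-1\in[-1,0)$. Expanding the product gives

$$m_k:=\rho^{-k-1}\,\ell\big(Q'Q^{k-1}Q'z\big)=1+2hu+h^2uu_k .$$

These numbers converge to $(1+hu)^2>0$ and are not eventually constant. So for any $\eta>0$ there are $k,k'$ with $m_k,m_{k'}>0$ and $1<m_k/m_{k'}<1+\eta$. Pad the two corresponding words with factors $Q$ to a common length $l$, and call the results $H$ and $H'$.

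For the states under consideration, $\ell(y)$ lies in a fixed interval $[c_1,c_2]\subset(0,\infty)$. Fix $J$ with $(m_k/m_{k'})^J>c_2/c_1$. For each $y$, choose $j\le J$ with

$$c_2\le\ell(y)\,(m_k/m_{k'})^j\le(1+\eta)c_2 .$$

Consider the word $Q^nH_1Q^n\cdots H_JQ^n$ in which $j$ of the $H_i$ equal $H$ and the others equal $H'$. By (10), it maps $y$ to

$$r_n\big(\alpha z+o(1)\big),\qquad r_n=c_2\,m_{k'}^J\,\rho^{\,n(J+1)+lJ},\qquad 1\le\alpha\le1+\eta .$$

The error is uniform in $y$ as $n\to\infty$, and $r_n$ does not depend on $y$. For small $\eta$ and large $n$, the image is therefore within $\theta|r_nz|/2$ of $r_nz$. We take $R=r_n^s$.

*Step 3: realizing the word.* Under (N2), the word prescribes finitely many weights in the support of $A$. With positive probability the actual weights are so close to these that the additional error is at most $\theta|r_nz|/2$. Only $J+1$ words occur, so this probability is bounded below uniformly in $y$.

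Under (N3), suppose the word extends over $n'$ layers. Prescribe the weights approximately, and only within distance $2n'$ of the cube. The part of $y$ within distance $n'$ of the cube meets only prescribed weights.

The remaining part never reaches the cube. It meets only weights that are close to $t^-<1$ or have mean 1. With conditional probability at least $1/2$ its final mass is at most twice its initial mass, and the word itself does not increase its mass. Since $r_n\to\infty$, this part is negligible. ∎

## 6 Proof of Theorem 2.1

Fix $\varepsilon>0$ so small that Proposition 4.2 applies and $|z|_\infty\ge4\varepsilon|z|$. Constants may now depend on $\varepsilon$. Let $\mathcal L$ be the set of $\varepsilon$-localized states in $\mathcal Y$. For $0<\lambda\le1$, put

$$F_\lambda(y)=F(\lambda\cdot y).$$

All estimates below are uniform in $\lambda$. By (5) and (6), every $\varepsilon$-localized array $y$ satisfies

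$$c\,G(\lambda|y|)\le F_\lambda(y)\le G(\lambda|y|). \tag{11}$$

If in addition $y'\ge0$ and $|y'-y|\le\theta|y|$ with $\theta\le1/2$, then (5)–(7) give

$$|F_\lambda(y')-F_\lambda(y)|\le\theta G(2\lambda|y|)+\theta G(\lambda|y|)\le C\theta F_\lambda(y). \tag{12}$$

### 6.1 Approximate harmonicity

Put $\gamma=(q-q')/(2q)$.

**Lemma 6.1.** *Let $y\in\mathcal L$ with $x=|y|\le1$, let $L\ge2$, and let $\tau\le\sigma_L$ be a stopping time. Then, for all $K\ge1$,*

$$\mathbb E\big[F_\lambda(y_\tau);\,\tau<\infty,\ |y_\tau|>Kx\big]\le C_LK^{q'-q}F_\lambda(y), \tag{13}$$

$$\Big|F_\lambda(y)-\mathbb E\big[F_\lambda(y_\tau);\,\tau<\infty,\ |y_\tau|\le\sqrt x\,\big]\Big|\le C_Lx^\gamma F_\lambda(y). \tag{14}$$

*Proof.* By (5), (6) and (11), the left side of (13) is at most

$$CF_\lambda(y)\,\mathbb E\big[(U_L/x)^{q'};\,U_L>Kx\big].$$

Proposition 4.2 gives (13).

For (14), consider first $\lambda=1$. By Lemma 3.1, $|\xi(y)-\xi(y_\tau)|\le U_L$ on $\{\tau<\infty\}$. On $\{\tau=\infty\}$ we have $\sigma_L=\infty$, and hence $\xi(y)\le U_L$. Using (7) and $f(u)\le u^q$, we obtain

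$$\begin{aligned}\big|F(y)-\mathbb E[F(y_\tau);\tau<\infty]\big|&\le\theta G(2x)+\theta\,\mathbb Ef(U_L/\theta)+\mathbb Ef(U_L)\\&\le C\theta G(x)+C_L\theta^{1-q}x^q .\end{aligned}$$

Take $\theta=x^{2\gamma}/2$. Then $\theta^{-q}x^q=2^qx^{q'}\le CG(x)$ by (6), so the right side is at most $C_Lx^\gamma G(x)$.

Now apply this bound to $\lambda\cdot y$, noting that $\sigma_L$ is invariant under scaling. Together with (11), and with (13) for $K=x^{-1/2}$, it gives (14). ∎

### 6.2 A boundary Harnack principle

Define

$$\Phi_\lambda(y)=\frac{F_\lambda(y)}{G(\lambda)F(y)} .$$

**Proposition 6.2.** *On $\{y\in\mathcal L:|y|\le1\}$ we have $c\le\Phi_\lambda\le C$ for all $\lambda\in(0,1]$. Moreover,*

$$\omega(x):=\sup_{0<\lambda\le1}\ \sup\big\{|\Phi_\lambda(y)-\Phi_\lambda(y')|:\ y,y'\in\mathcal L,\ |y|,|y'|\le x\big\}$$

*tends to 0 as $x\to0$.*

*Proof.* *Step 1: a mean value property.* For $y$ and $\tau$ as in Lemma 6.1, with $|y|$ small, define the probability measure

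$$\Pi_\tau(y,\cdot)=\frac{\mathbb E\big[F(y_\tau);\ \tau<\infty,\ |y_\tau|\le\sqrt{|y|},\ y_\tau\in\cdot\,\big]}{\mathbb E\big[F(y_\tau);\ \tau<\infty,\ |y_\tau|\le\sqrt{|y|}\,\big]} .$$

Applying (14) to both $F_\lambda$ and $F$ gives

$$\Pi_\tau\Phi_\lambda(y)=\Phi_\lambda(y)\,e^{O_L(|y|^\gamma)} . \tag{15}$$

Fix $x_0\le1/4$ such that the factor $C_Lx_0^\gamma$ in (14) is at most $1/2$ for $L=2$. Let $y\in\mathcal L$ with $|y|\le x\le x_0$. Starting from $y$, run the Markov chain with kernel $\Pi_{\sigma_2}$ until its mass exceeds $x$, and call the final state $\zeta$. Then $\zeta\in\mathcal L$ and $x<|\zeta|\le\sqrt x$.

The mass at least doubles in each step. So the number of steps is bounded for given $y$, and the exponents in (15) add up to $O(x^\gamma)$. Writing $\widehat{\mathbb P}$ for the law of this chain, we get

$$\Phi_\lambda(y)=e^{O(x^\gamma)}\,\widehat{\mathbb E}\,\Phi_\lambda(\zeta). \tag{16}$$

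By (13), a step from mass $x'\le x$ lands above $Kx$ with probability at most $C(x'/(Kx))^{q-q'}$. These bounds also sum geometrically. Hence we can fix $K$, independent of $x$ and $y$, with

$$\widehat{\mathbb P}\big[\,|\zeta|\le Kx\,\big]\ge1/2 . \tag{17}$$

By (6) and (11), $\Phi_\lambda$ lies between two positive constants on $\{y\in\mathcal L:x_0<|y|\le1\}$. Formula (16) with $x=x_0$ extends these bounds to all smaller masses. This proves the first assertion.

*Step 2: a common component.* Let $\theta\in(0,\varepsilon]$ be small. Take $R$ and $c_0$ from Proposition 5.1 for these $\varepsilon,\theta,K$, and put $L=2\mu/c_0$. For small $x$, define the reference array

$$z_x=(Rx)\cdot z .$$

Let $y\in\mathcal L$ with $x<|y|\le Kx$. Let $\tau'$ be the first time at which $y_n$ is within $\theta|z_x|$ of a translate of $z_x$. Proposition 5.1, applied to $x^{-1}\cdot y$, gives $\mathbb P[\tau'<\infty]\ge c_0$. Lemma 3.1 gives $\mathbb P[\sigma_L<\infty]\le\mu/L$. Hence $\mathbb P[\tau'<\sigma_L]\ge c_0/2$.

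Put $\tau=\tau'\wedge\sigma_L$. On $\{\tau'<\infty\}$ we have $|y_{\tau'}|_\infty\ge3\varepsilon|z_x|$ and $|y_{\tau'}|\le2|z_x|$. Thus $y_\tau\in\mathcal L$ whenever $\tau<\infty$, and $|y_{\tau'}|\le\sqrt{|y|}$ for small $x$. By (6), (11) and (12), we also have on $\{\tau'<\infty\}$

$$F(y_{\tau'})\ge c_\theta F(y),\qquad |\Phi_\lambda(y_{\tau'})-\Phi_\lambda(z_x)|\le C_1\theta .$$

Here $c_\theta>0$ may depend on $\theta$, but $C_1$ does not. It follows that $\Pi_\tau(y,\cdot)$ gives mass at least $c_\theta'>0$ to the set

$$\mathcal A=\big\{y'\in\mathcal L:\ |\Phi_\lambda(y')-\Phi_\lambda(z_x)|\le C_1\theta\big\}.$$

This set does not depend on $y$.

*Step 3: decay of the oscillation.* Start from any $y\in\mathcal L$ with $|y|\le x$ and move to $\zeta$ as in Step 1. If $|\zeta|\le Kx$, make one further move with the kernel of Step 2. For small $x$ this produces a probability measure on $\{y'\in\mathcal L:|y'|\le x^{1/3}\}$.

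By (15) and (16), the mean of $\Phi_\lambda$ under this measure is $\Phi_\lambda(y)+O_\theta(x^\gamma)$. By (17), the measure gives mass at least $b=c_\theta'/2$ to $\mathcal A$. For two starting states, split off from each measure a part of mass exactly $b$ carried by $\mathcal A$. Comparing the two means gives

$$\omega(x)\le(1-b)\,\omega(x^{1/3})+2bC_1\theta+O_\theta(x^\gamma).$$

The function $\omega$ is bounded and monotone. Letting $x\to0$ yields $\omega(0+)\le2C_1\theta$, and $\theta$ was arbitrary. ∎

### 6.3 The power law

By Proposition 6.2, the ratio $F(\lambda\cdot y)/F(y)$ has a limit $\pi(\lambda)\in(0,1]$ as $|y|\to0$ in $\mathcal L$. Since the bounds are uniform in $\lambda$,

$$\sup_{0<\lambda\le1}\Big|\log\frac{F(\lambda\cdot y)}{\pi(\lambda)F(y)}\Big|\longrightarrow0\qquad(|y|\to0,\ y\in\mathcal L). \tag{18}$$

Taking multiples of $\delta_0$ shows that $\pi(\lambda)=\lim_{x\to0}G(\lambda x)/G(x)$. So $\pi$ is monotone and multiplicative, which means $\pi(\lambda)=\lambda^\alpha$ for some $\alpha\ge0$.

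Fix $y\in\mathcal L$. Statement (18) is the Cauchy criterion for $\log\big(x^{-\alpha}F(x\cdot y)\big)$ as $x\to0$. Hence $F(x\cdot y)\sim c_yx^\alpha$ with $0<c_y<\infty$. Equivalently,

$$\int_t^\infty\mathbb P[\xi(y)>u]\,du\sim c_y\,t^{1-\alpha}\qquad(t\to\infty).$$

The left side tends to 0, so $\alpha>1$. The monotone density theorem now gives

$$\mathbb P[\xi(y)>t]\sim(\alpha-1)\,c_y\,t^{-\alpha}. \tag{19}$$

Every nonzero $y\in\mathcal Y$ is $\varepsilon$-localized for small $\varepsilon$, and $\alpha$ does not depend on $\varepsilon$. So (19) holds for all such $y$.

It remains to show that $\kappa=s\alpha$. From (4) and (19) we get $\mathbb P[M^s>r]\le r^{-\alpha}$ for $r>1$.

For the lower bound, explore $x\cdot\delta_0$ with $x\le x_0$. Apply (14) with $\lambda=1$ and $\tau=\sigma_2$ repeatedly, until the mass exceeds $x_0$. As in (16), the error factors have a bounded product. The final state is localized and has mass in $(x_0,1]$. Therefore

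$$G(x)\le C\,G(1)\,\mathbb P[xM^s\ge\varepsilon x_0].$$

Since $G(x)\sim cx^\alpha$, this gives $\mathbb P[M^s>r]\ge cr^{-\alpha}$. Thus $\kappa=s\alpha$.

Taking $y=\delta_0$, $y=\mathbf a_0$ or a finitely supported $y$ in (19) proves the tail assertions of Theorem 2.1. Its last assertion is part of Lemma 3.2. ∎

## 7 The ARCH(∞) model and the polymer revisited

Two simple criteria verify the condition on $A$ in (3).

First, suppose that $1<a_g^p\,\mathbb EA^p<\infty$ for some $g$. The same inequality then holds for some $r<p$. The path with $n$ steps equal to $g$ gives $\mathbb EM^r\ge(a_g^r\,\mathbb EA^r)^n\to\infty$. Hence $\kappa<p$.

Second, suppose that $\mathbb P[M>r]>0$ for some $r>1$. Restarting at the first site whose weight exceeds $r$ gives $\mathbb P[M>r^k]\ge\mathbb P[M>r]^k$. Hence $\kappa<\infty$, which suffices if $A$ has all moments.

*Proof of Theorem 2.2.* Put $X_n=R_n^2$ and $A=Z^2$. Then (2) holds with $\Psi(x)=A(\beta+x)$ and $B=1\vee\beta A$. Subadditivity gives

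$$\sum_v\mathbb EW_v^s\le\sum_{k\ge0}\Big(\mathbb EA^s\sum_ja_j^s\Big)^k<\infty .$$

The causal solution is $X_0=\beta\sum_vW_vA_v$, and it has a finite moment of order $s$. So we are in Case 1, and $\Psi(x)\ge Ax$.

For Gaussian or Student $Z$, condition (N1) holds. The first criterion applies, because $a_j^p\,\mathbb EA^p\to\infty$ as $p$ increases to the supremum of the finite moments, for any $j$ with $a_j>0$.

Under the alternative hypothesis, choose $t$ with $t\sum_ja_j>1$ and $\mathbb P[A\ge t]>0$. On the event that $n$ consecutive weights are at least $t$, the renewal computation in Section 5 shows that $W_{-n}$ is exponentially large. So the second criterion applies.

Theorem 2.1 now gives the tails of $R_0^2=X_0$ and of $\sigma_0^2=\beta+Y_0$.

Suppose finally that $\mathbb EA\sum_ja_j=1$. Then $\sum_vy_n(v)$ is a nonnegative martingale, so $\mathbb P[M>t]\le1/t$ and $\kappa\ge1$. Taking expectations in (2) shows that $\mathbb EX_0=\infty$, so $\kappa\le1$. ∎

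*Proof of Theorem 2.3.* Reverse time and put $A=e^{\beta\omega-\Lambda(\beta)}$. Then $\mathcal Z_\infty$ has the law of $Y_0$. The condition $\mathbb P[\mathcal Z_\infty>0]>0$ is equivalent to $\mathbb E\mathcal Z_\infty=1$ by [5]. So Case 2 and (N3) hold.

Choose $t>1$ with $\mathbb P[A\ge t]>0$. With positive probability, all weights on the paths of length $n$ from the origin are at least $t$. On this event $M\ge t^n/(2n+1)^d$, which exceeds 1 for large $n$. Since $A$ has all moments, the second criterion gives (3).

Theorem 2.1 yields $\mathbb P[\mathcal Z_\infty>t]\sim Ct^{-\kappa}$. By uniform integrability, $\sup_n\mathbb E\mathcal Z_n^r=\mathbb E\mathcal Z_\infty^r$ for $r\ge1$. Therefore $\kappa=p^*$. ∎
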